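\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\providecommand{\ip}[1]{\langle#1\rangle}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
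\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Euler Equations with Conservative Random Diffusion]{The 3D Euler Equations with Conservative Random Diffusion: Global Solutions and Blow-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb the incompressible Euler equations on $\T^3$ by a linear noise of order $s\in(\frac12,1]$, white in time, whose flow is an isometry of every Sobolev space $H^m$. For strong noise we show that, with high probability, any given nonzero smooth datum has a global smooth solution if $s=1$, and blows up in finite time if $s<1$. The question is motivated by work of Buckmaster, Nahmod, Staffilani and Widmayer \cite{BNSW}.
\end{abstract}

\maketitle

\section{Introduction}
This article locates the threshold for \emph{regularization by noise} in an inviscid fluid, for a noise that cannot remove energy. Smooth solutions of the 3D Euler equations can blow up, according to the recent constructions \cite{OAI,Zheng,ABC}, the last of which is set on the torus. One would like to know when randomness alone prevents this, and when it makes matters worse.

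Glatt-Holtz and Vicol \cite{GV} obtained global Euler solutions with high probability for the It\^o noise $\nu u\,dW_t$. Buckmaster, Nahmod, Staffilani and Widmayer \cite{BNSW} did so for the SQG equation, a model for 3D Euler, with Gevrey data and the random diffusion $\nu\abs{\nabla}^s\theta\,dW_t$, $\frac12<s\le1$. See \cite{RS,HLL} for other equations. These noises do not conserve energy, and a change of variables turns them into damping or diffusion. As observed in \cite{RS}, the diffusion disappears in the Stratonovich interpretation. Superlinear noise prevents Euler blow-up almost surely \cite{BMX,Bag}. Transport noise gives global solutions with high probability in the presence of viscosity \cite{FL,Agr}, and a noise conserving a norm $H^m$ with $m>\frac52$ delays Euler blow-up beyond any prescribed time \cite{JR}. None of these works gives global smooth Euler solutions for a noise that is both linear and energy conserving.

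We study a conservative counterpart of random diffusion. Let $V$ be the space of real, mean zero, divergence free fields in $L^2(\T^3)$, where $\T^3=(\R/2\pi\Z)^3$ carries the normalized measure. Let $V_n\subset V$ be the eigenspace of $-\Delta$ with eigenvalue $n$. It has dimension $d_n=2\#\{k\in\Z^3:\abs k^2=n\}\ge12$. Choose an orthonormal basis $(\psi_i)_{i\in I_n}$ of $V_n$, and put
\[
 J_{ij}f=\ip{f,\psi_i}\psi_j-\ip{f,\psi_j}\psi_i,\qquad
 \bW_t=\sum_n\frac1{\sqrt{d_n-1}}\sum_{i,j\in I_n,\ i<j}W^{ij}_tJ_{ij},
\]
with independent standard Wiener processes $W^{ij}$. Thus $\bW$ is a Brownian motion in the skew-adjoint operators that commute with the Laplacian, and its law does not depend on the bases. Our equation is
\begin{equation}\label{eq:main}
 du+B(u,u)\,dt=\nu\abs{\nabla}^s\circ d\bW_t\,u,\qquad u(0)=u_0,
\end{equation}
where $B(f,g)$ is the Leray projection of $f\cdot\nabla g$ and $\circ$ denotes Stratonovich integration.

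The It\^o correction in \eqref{eq:main} is $-\frac12\nu^2\abs\nabla^{2s}u$, the same diffusion as in the transformed equation of \cite{BNSW}. Here, however, the noise only rotates each $V_n$. It neither dissipates energy nor moves it between wave numbers, so all $H^m$ energy identities are those of the deterministic Euler equations. Smooth data have a unique smooth solution up to a maximal time $T^*$ (Proposition \ref{prop:local}).

\begin{theorem}\label{thm:short}
Let $\frac12<s\le1$ and $j\ge1$. There is $C=C(s,j)$ such that for every smooth $u_0\in V\setminus\{0\}$ and every $\nu>0$, the following holds on an event $\Omega_0$ with
\[
 \Pb(\Omega_0)\ge1-C\varepsilon^j,\qquad \varepsilon:=\frac{\norm{u_0}_{H^2}^3}{\nu^2\norm{u_0}_{L^2}^2}.
\]
\begin{enumerate}
\item If $s=1$, the solution of \eqref{eq:main} is global and smooth. Moreover
\[
 \limsup_{t\to\infty}t^{-1/2}\log\norm{u(t)}_{H^1}>0.
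\]
\item If $s<1$, it blows up: $T^*<\infty$ and $\int_0^{T^*}\norm{\operatorname{curl}u}_{L^\infty}dt=\infty$. Moreover
\[
 \E[1_{\Omega_0}T^*]\le C\nu^2\norm{u_0}_{L^2}^{-2}.
\]
\end{enumerate}
\end{theorem}

A more detailed statement is Theorem \ref{thm:full}. Part (1) applies in particular to data that blow up without noise. It is an energy supercritical result: even a true dissipation $\abs\nabla^{2s}$ makes the energy critical only at the Lions exponent $s=\frac54$. Part (2) shows that order one is sharp. It applies even to steady flows such as $(\sin x_2,0,0)$, for which the singularity is caused by a noise that preserves every $H^m$ norm. Noise-induced blow-up is known for the supercritical focusing Schr\"odinger equation \cite{dBD}, where it rests on a virial identity.

Both parts come from an energy cascade driven by the nonlinearity. If $E_N$ is the energy at frequencies of size $N$, the flux through these frequencies is of order $\nu^{-2}N^{2-2s}E_N^2$. For $s<1$ the times needed to cross the dyadic scales are summable. For $s=1$ they are not, and the cascade becomes useful: it carries the energy to frequencies at which the noise is ever less likely to let it concentrate in space.

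Several ingredients have a history. Conservative noise as a source of local equilibrium goes back to \cite{OVY}, and phase noise is used in wave turbulence in \cite{Faou,ST}. We split off a stochastic convolution as in \cite{DD}; its gain of integrability is the effect behind probabilistic scaling \cite{DNY}. Our correctors follow the perturbed test function method \cite{PSV}. The averaged flux that emerges has the form postulated in the Markovian closures of turbulence \cite{Ors,FLB}, for which a finite time singularity was predicted \cite{AL}. We exploit its sign in the spirit of proofs of gelation and of energy cascade for kinetic equations \cite{EMP,SoT}. The main work here is to prove this sign on the lattice, and to justify the averaging at a fixed $\nu$, for all frequencies and all times at once.

The noise is nonlocal and is not of transport type. We do not treat $s\le\frac12$ or the complement of $\Omega_0$. The sign of the flux is a three-dimensional computation, and we make no claim for SQG. The constant $C$ is ineffective, because we use Siegel's lower bound for $d_n$.

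\subsection*{Overview of the Article}
Section \ref{sec:transf} rewrites the equation and fixes notation, and Section \ref{sec:lwp} gives the local theory. In Section \ref{sec:conc} we show that the solution does not concentrate in space before a stopping time $\tau$. The central estimate, Proposition \ref{prop:energy} in Section \ref{sec:energy}, limits how long energy can remain at a given frequency. It uses the positivity of the averaged flux, proved in Section \ref{sec:flux}. Section \ref{sec:global} deduces the main theorem.

\section{Transformation of the Equation}\label{sec:transf}
Replacing $u$ by $\frac2{\nu^2}u(\frac{2t}{\nu^2})$, we assume until the end of Section \ref{sec:global} that $\nu^2=2$. Put $A=\abs\nabla^{2s}$, and let $\pi_n$ be the projection onto $V_n$.

Let $\Gamma_t$ solve $d\Gamma=\sqrt2\abs\nabla^s\circ d\bW\,\Gamma$ with $\Gamma_0=\mathrm{Id}$. Its restrictions to the $V_n$ are independent Brownian motions on $SO(V_n)$. Hence $\Gamma_t$ is a strongly continuous family of isometries of each $H^m$, and it commutes with radial Fourier multipliers. For $U=\Gamma^{-1}u$, equation \eqref{eq:main} becomes
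\begin{equation}\label{eq:path}
 \partial_tU+\Gamma^{-1}B(\Gamma U,\Gamma U)=0.
\end{equation}

We also need the It\^o form. Since $\sum_{i<j}J_{ij}^2=-(d_n-1)$ on $V_n$, it reads
\begin{equation}\label{eq:ito}
 du+B(u,u)\,dt=-Au\,dt+d\cM,
\end{equation}
where $\cM$ is a martingale. By Lagrange's identity, with $e_n=\norm{\pi_nu}_2^2$,
\begin{equation}\label{eq:cov}
 d[\ip{\cM,f},\ip{\cM,g}]=\sum_n\frac{2n^s}{d_n-1}\Big(e_n\ip{\pi_nf,\pi_ng}-\ip{\pi_nu,f}\ip{\pi_nu,g}\Big)dt.
\end{equation}
Translations act on $V_n$ as elements of $SO(V_n)$. Therefore
\begin{equation}\label{eq:flat}
 \sum_{i\in I_n}\abs{\psi_i(x)}^2=d_n\quad\text{for all }x,\qquad \norm{\pi_nf}_\infty\le d_n^{1/2}\norm{\pi_nf}_2.
\end{equation}

\subsection{Dyadic Setup}
We write $\norm\cdot_q$ for the $L^q(\T^3)$ norm and $\norm f_{H^m}=\norm{\abs\nabla^mf}_2$. Let $P_N$, $N=1,2,4,\dots$, be smooth radial Littlewood--Paley projections, supported in $N/2<\abs k<2N$. Put $f_N=P_Nf$, $f_{\le N}=\sum_{K\le N}f_K$ and $f_{>N}=f-f_{\le N}$; in the last two, $N$ may be any positive number. We use Bernstein's inequalities and the bound $\norm{e^{-tA}f_N}_q\lesssim e^{-ctN^{2s}}\norm{f_N}_q$ freely.

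Fix the exponents
\[
 \gamma=2s-1,\qquad\beta=\frac{1-s}2,\qquad\alpha=\frac\gamma{100},\qquad p\ge\frac3{\alpha^2},\qquad\delta=\frac3p\le\alpha^2.
\]
Implicit constants depend only on $s$ and $p$. From Section \ref{sec:conc} on we assume
\begin{equation}\label{eq:small}
 E:=\norm{u_0}_2^2=\eta^3>0,\qquad\norm{u_0}_{H^2}\le\eta,
\end{equation}
with $\eta$ sufficiently small in terms of $s$ and $p$.

\section{Local Well-Posedness}\label{sec:lwp}
\begin{proposition}\label{prop:local}
For smooth $u_0\in V$, equation \eqref{eq:main} has a unique maximal adapted solution that belongs to $C([0,T^*),H^m)$ for all $m$. It conserves $\norm u_2$. If $T^*<\infty$, then $\norm{u(t)}_{H^3}\to\infty$ as $t\uparrow T^*$, and $\int_0^{T^*}\norm{\operatorname{curl}u}_\infty dt=\infty$.
\end{proposition}

\begin{proof}
Fix a path of $\Gamma$ and consider \eqref{eq:path}. The projections onto $\bigoplus_{n\le n_0}V_n$ commute with $\Gamma$, and $\Gamma$ preserves all $H^m$ inner products. So the Galerkin approximations, as well as solutions $u,u'$, obey the usual inequalities
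\[
 \frac d{dt}\norm u_{H^m}^2\le C_m\norm{\nabla u}_\infty\norm u_{H^m}^2,\qquad
 \frac d{dt}\norm{u-u'}_2^2\le2\norm{\nabla u}_\infty\norm{u-u'}_2^2,
\]
and conserve energy. The energy method \cite[Chapter 3]{MB} gives existence, uniqueness and continuation as long as the $H^3$ norm is bounded. The solution is adapted because the approximations are. The last assertion follows from the first inequality and the logarithmic bound for $\norm{\nabla u}_\infty$ of \cite{BKM}.
\end{proof}

\section{Absence of Concentration}\label{sec:conc}
Decompose
\[
 u=Z+v,\qquad Z(t)=\int_0^te^{-(t-t')A}d\cM(t'),\qquad \partial_tv+Av=-B(u,u),\quad v(0)=u_0.
\]
Both parts are continuous in every $H^m$ on $[0,T^*)$. The effect of very high frequencies on low ones is measured by
\[
 Y_K=\sum_{K/8\le K'\le K}\ \sum_{0<\abs q\le K^\alpha}\big|\widehat{Z_K\otimes Z_{K'}}(q)\big|,\qquad Y=\sum_KY_K.
\]

\begin{definition}
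Let
\[
 \tau=T^*\wedge\inf\Big\{t<T^*:\ \sup_NN^{-\delta}\norm{Z_N(t)}_p\ge\eta\ \text{ or }\int_0^tY^p\,dt'\ge\eta^{2p}\Big\},
\]
and $\sigma_i=\tau\wedge i\wedge\inf\{t:\norm{u(t)}_{H^3}\ge i\}$, so that $\sigma_i\uparrow\tau$. We let $\sigma$ denote any one of the $\sigma_i$, and write
\[
 \norm f_{L^rL^q}=\Big(\E\int_0^\sigma\norm{f(t)}_q^r\,dt\Big)^{1/r},
\]
and similarly $\norm\cdot_{L^r}$ for scalar processes. All estimates are uniform in $i$.
\end{definition}

\begin{lemma}\label{lem:Z}
For $2\le r\le p$ and $t_0<\infty$,
\begin{gather}
 \norm{Z_N}_{L^rL^p}\lesssim\norm{u_N}_{L^rL^2},\qquad \E\norm{Z_N(\sigma)}_p^p\lesssim N^2\norm{u_N}_{L^pL^2}^p,\label{eq:Z}\\
 \norm{Y_K}_{L^r}\lesssim K^{-1/10}\max_{K/8\le K'\le K}\norm{u_{K'}}_{L^{2r}L^2}^2,\label{eq:Y}\\
 \E\int_0^{\sigma\wedge t_0}\sup_{q\ge2}q^{-1}\norm{Z}_q^2\,dt\le C(t_0).\label{eq:gauss}
\end{gather}
\end{lemma}

\begin{proof}
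Fix $t$. For $t_1\le t$ consider the martingale and the increasing process
\[
 z(t_1)=\int_0^{t_1\wedge\sigma}e^{-(t-t')A}d\cM(t'),\qquad
 \cV_N(t_1)=\sum_n\int_0^{t_1\wedge\sigma}n^se^{-2n^s(t-t')}\norm{\pi_nu_N(t')}_2^2\,dt'.
\]
Then $z(t)=Z(t)$ on $\{t\le\sigma\}$. Define $\cV$ likewise with $u$ in place of $u_N$, and denote the values at $t_1=t$ by $\cV_N^t$ and $\cV^t$. Young's inequality gives
\begin{equation}\label{eq:young}
 \int_0^\infty(\cV_N^t)^a\,dt\lesssim\int_0^\sigma\norm{u_N}_2^{2a}\,dt,\qquad 1\le a\le p.
\end{equation}
We use Lenglart's inequality \cite[Proposition IV.4.7]{RY}: if $x\ge0$ and $y$ are continuous adapted processes starting at $0$, $y$ is increasing, and $\E x\le\E y$ at all bounded stopping times, then $\E\sup x^a\le C_a\E\sup y^a$ for $0<a<1$.

\emph{Proof of \eqref{eq:Z}.} By \eqref{eq:cov} and \eqref{eq:flat}, the quadratic variation of $z_N(\cdot,x)$ is at most $C\cV_N$ for every $x$. The Burkholder--Davis--Gundy (BDG) inequality gives $\E\sup\norm{z_N}_p^p\lesssim\E\cV_N^{p/2}$ up to any stopping time. Lenglart's inequality then gives $\E\norm{z_N(t)}_p^r\lesssim\E(\cV_N^t)^{r/2}$, and \eqref{eq:young} yields the first bound. By It\^o's formula, the drift of $\norm{Z_N}_p^p$ is at most $CN^{2s}(\norm{Z_N}_p^p+\norm{u_N}_2^p)$. This yields the second.

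\emph{Proof of \eqref{eq:Y}.} By the theorems of Gauss and Siegel \cite{Gro,Sie}, an integer $n\not\equiv0,4,7\pmod8$ has at least $cn^{1/3}$ representations as a sum of three squares. So if $k=2^ak'$ with $k'\in\Z^3\setminus2\Z^3$, then $d_{\abs k^2}\gtrsim\abs{k'}^{2/3}$. Call $k$ \emph{good} if $d_{\abs k^2}\ge c_0K^{1/2}$, where $c_0$ is a small constant. Suppose $0<\abs q\le K^\alpha$ and $\abs k,\abs{q-k}\ge K/16$. A power of $2$ dividing both $k$ and $q-k$ is at most $\abs q\le K^{1/4}$. Hence at least one of $k$ and $q-k$ is good.

Let $a_k$ and $b_k$ be the Fourier coefficients of $z_K$ and $z_{K'}$, and put $y=\sum_ka_k\otimes b_{q-k}$ and $\cV'=\cV_K+\cV_{K'}$. We apply It\^o's product rule to $y$. By \eqref{eq:cov}, the quadratic variation of $\sum_kda_k\otimes b_{q-k}$ is at most
\[
 C\max_{K^2/4<n<4K^2}\Big(\frac1{d_n}\sum_{\abs k^2=n}\abs{b_{q-k}}^2\Big)d\cV'
 \lesssim\Big(K^{-1/2}\norm{z_{K'}}_2^2+\max_{k\text{ good}}\abs{b_k}^2\Big)d\cV'.
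\]
Here we distinguished whether or not the sphere $\abs k^2=n$ is good. There are $O(K^3)$ good coefficients $b_k$, each with quadratic variation $O(K^{-1/2}\cV')$. The sum $\sum_ka_k\otimes db_{q-k}$ is treated in the same way. In the covariation of $a_k$ and $b_{q-k}$, the first term of \eqref{eq:cov} vanishes because $q\ne0$. The second requires $\abs k=\abs{q-k}$, so that $k$ is good. These covariations therefore sum to $O(K^{-1/2}\cV')$.

The BDG and Cauchy--Schwarz inequalities now give $\E\abs y^p\lesssim K^{3-p/4}\E(\cV')^p$ at any stopping time. By Lenglart's inequality, $\E\abs{y(t)}^r\lesssim K^{-r/5}\E\cV'(t)^r$. Integrate in $t$ using \eqref{eq:young}, and sum over $K'$ and the $O(K^{3\alpha})$ values of $q$.

\emph{Proof of \eqref{eq:gauss}.} For $g\ge0$ we have $\int_0^{t_0}\cV^tg(t)\,dt\lesssim E\int_0^{t_0}g^*$, where $g^*$ is the Hardy--Littlewood maximal function. By duality, $\int_0^{t_0}(\cV^t)^3dt\lesssim t_0$. The exponential martingale inequality gives
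\[
 \Pb\big(\abs{z(t,x)}>h,\ \cV^t\le\lambda\big)\le Ce^{-ch^2/\lambda}.
\]
The quantity $\zeta=\sup_{q\ge2}q^{-1}\norm{z(t)}_q^2$ is at most $C\lambda\int e^{c\abs{z(t,x)}^2/4\lambda}dx$. Thus $\E[\zeta^21_{\cV^t\le\lambda}]\lesssim\lambda^2$. Summing over dyadic $\lambda\ge2$,
\[
 \E\zeta\lesssim1+\sum_\lambda\lambda\,\Pb(\cV^t>\lambda/2)^{1/2}\lesssim1+\E(\cV^t)^3.
\]
Integrating in $t$ completes the proof.
\end{proof}

Define the finite quantities
\[
 X=\eta+\sup_NN^{\beta-\delta}\norm{u_N}_{L^4L^\infty},\qquad X_2=\sup_NN^\beta\norm{u_N}_{L^4L^2}.
\]

\begin{proposition}\label{prop:conc}
On $[0,\sigma]$ we have
\begin{equation}\label{eq:point}
 \norm{v_N}_\infty\lesssim\eta N^{-\gamma/2},\qquad\norm{u_N}_\infty\lesssim\eta N^{2\delta}.
\end{equation}
Moreover $X\lesssim\eta+X_2$, and for $0<N'\le N$,
\begin{align}
 \norm{P_NB(u,u)}_{L^4L^\infty}&\lesssim\eta N^{1+3\alpha-\beta}X,\label{eq:B4}\\
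 \norm{P_NB(u_{>N'},u_{>N'})}_{L^2L^\infty}&\lesssim N^{1+3\alpha-\beta}(N')^{-\beta}X^2.\label{eq:B2}
\end{align}
\end{proposition}

\begin{proof}
Sort the terms of $u\otimes u$ by their larger frequency $K$, and put $K_N=(2N)^{1/\alpha}$. If $K>K_N$, only factors with $K'\ge K/8$ contribute to $P_N$. For these we write
\[
 u_K\otimes u_{K'}=Z_K\otimes Z_{K'}+v_K\otimes u_{K'}+Z_K\otimes v_{K'}
\]
and sum the Fourier coefficients with $0<\abs q<2N$. This gives
\begin{equation}\label{eq:split}
\begin{aligned}
 N^{-1}\norm{P_NB(u,u)}_\infty\lesssim{}&\sum_{N/8\le K\le K_N}\ \sum_{K'\le K}\norm{u_K}_\infty\norm{u_{K'}}_\infty+\sum_{K>K_N}Y_K\\
 &+\sum_{K>K_N}K^{3\alpha}\sum_{K/8\le K',K''\le K}\norm{v_{K'}}_2\big(\norm{u_{K''}}_2+\norm{Z_{K''}}_2\big).
\end{aligned}
\end{equation}

By the definition of $\tau$, $\norm{Z_N}_\infty\lesssim\eta N^{2\delta}$. Suppose that the first bound in \eqref{eq:point} holds with a constant $C_1$ up to some time. Then so does the second, and the right side of \eqref{eq:split} is at most $C(C_1)\eta^2N^{4\alpha}+Y$. Duhamel's formula, \eqref{eq:small} and H\"older's inequality in time give
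\[
 \norm{v_N}_\infty\le C\eta N^{-1/2}+C(C_1)\eta^2N^{4\alpha-\gamma}.
\]
For $C_1$ large and then $\eta$ small, \eqref{eq:point} follows by continuity.

Next take the $L^4$ norm of \eqref{eq:split}. We use \eqref{eq:point} for $u_{K'}$ in the first sum and for $v_{K'}$ in the last. We use \eqref{eq:Y} and $\norm u_2\le\eta$ for $Y_K$. The remaining factor in each term is $O(K^{\delta-\beta}X)$ in $L^4$, by \eqref{eq:Z}. Since $K_N^{3\delta}\lesssim N^{3\alpha}$, this proves \eqref{eq:B4}. Duhamel's formula and Young's inequality then yield
\begin{equation}\label{eq:v4}
 \norm{v_N}_{L^4L^\infty}\lesssim\eta(1+X)N^{-\beta-\gamma/2}.
\end{equation}
Together with \eqref{eq:Z} and Bernstein's inequality this gives $X\lesssim\eta+X_2+\eta X$, and we absorb the last term.

Finally, \eqref{eq:split} also holds for $B(u_{>N'},u_{>N'})$, with the restriction $K'>N'$ in the first sum. Take its $L^2$ norm, using \eqref{eq:Y} for $Y_K$ and placing every other factor in $L^4$. By \eqref{eq:Z}, \eqref{eq:v4} and $\eta(1+X)\le2X$ we obtain \eqref{eq:B2}.
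\end{proof}

\section{Energy Estimates}\label{sec:energy}
The aim of this section is the following bound, which holds over the entire time interval $[0,\tau)$.

\begin{proposition}\label{prop:energy}
For every $N$,
\[
 \E\int_0^\tau\norm{u_N}_2^4\,dt\lesssim EN^{2s-2}.
\]
\end{proposition}

We first introduce the objects in its proof. For a multilinear map $G$ we write $G(u)=G(u,\dots,u)$ and $\cI(G)=\E\int_0^\sigma G(u)\,dt$. A bar denotes the average over the Haar measure of $\prod_nSO(V_n)$, acting on all arguments simultaneously. The generator of \eqref{eq:main} is $\cS+\cB$, where
\[
 \cS=\sum_n\frac{n^s}{d_n-1}\sum_{i,j\in I_n,\ i<j}(J_{ij}u\cdot\nabla_u)^2,\qquad\cB F(u)=-DF(u)[B(u,u)].
\]

For a smooth function $\phi$ on $(0,\infty)$, the noise conserves $\ip{\phi(\abs\nabla)u,u}$. Hence
\begin{equation}\label{eq:flux}
 \frac d{dt}\ip{\phi(\abs\nabla)u,u}=\Pi(u):=-2\ip{B(u,u),\phi(\abs\nabla)u}.
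\end{equation}
We regard the flux $\Pi$ as a symmetric trilinear map, and define its corrector by
\[
 \Theta(f,g,h)=\sum_{l,m,n}\theta_{lmn}\Pi(\pi_lf,\pi_mg,\pi_nh).
\]
Here $\theta$ is symmetric in its indices and $\theta_{lmn}=(l^s+m^s+n^s)^{-1}$, except that
\[
 \theta_{lnn}=\Big(l^s+\frac{2d_n}{d_n-1}n^s\Big)^{-1}\qquad\text{for }l\ne n.
\]
The \emph{averaged flux} is $\cK=\overline{\cB\Theta}$. We call $\phi$ a \emph{bounded weight} if $\abs{\lambda^j\phi^{(j)}(\lambda)}\lesssim1$ for $0\le j\le6$.

\begin{proof}[Proof of Proposition \ref{prop:energy}]
By Proposition \ref{prop:positive} below, for each $N$ there is a bounded weight, with constants independent of $N$, such that $\cK(u)\gtrsim N^{2-2s}\norm{u_N}_2^4$. By \eqref{eq:flux}, $\cI(\Pi)\lesssim E$. Lemma \ref{lem:average} below therefore gives
\[
 X_2^4\lesssim E+\eta^{1/2}X^4.
\]
Since $X^4\lesssim E+X_2^4$ by Proposition \ref{prop:conc}, we obtain $X_2^4\lesssim E$. Now let $\sigma\uparrow\tau$.
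\end{proof}

For a dyadic triple $\bN=(N_1\le N_2\le N_3)$ write $L=N_1$ and $M=N_3$. Let $\Pi_\bN(f_1,f_2,f_3)$ be $\Pi(P_{N_1}f_1,P_{N_2}f_2,P_{N_3}f_3)$ times the number of distinct permutations of $\bN$, and define $\Theta_\bN$ likewise. Then $\Pi(u)=\sum_\bN\Pi_\bN(u)$, and only triples with $M\le8N_2$ contribute.

\begin{lemma}\label{lem:cubic}
We have $\cS\Theta_\bN(u)=-\Pi_\bN(u)$. Suppose that $\abs{\lambda^j\phi^{(j)}(\lambda)}\le\Lambda$ for $\lambda\le64M$ and $0\le j\le6$. Then, for any permutation $(q_1,q_2,q_3)$ of $(\infty,2,2)$,
\[
 \abs{\Pi_\bN(f_1,f_2,f_3)}+M^{2s}\abs{\Theta_\bN(f_1,f_2,f_3)}\lesssim\Lambda L\prod_{i=1}^3\norm{P_{N_i}f_i}_{q_i}.
\]
\end{lemma}

\begin{proof}
Take the $\psi_i$ to be sine and cosine plane waves, and write $u=\sum u_i\psi_i$. The Euler vector field is $\dot u_i=\frac12\sum_{j,k}c_{i|jk}u_ju_k$, where
\begin{equation}\label{eq:c}
 c_{i|jk}=-\ip{B(\psi_j,\psi_k)+B(\psi_k,\psi_j),\psi_i},\qquad c_{i|jk}+c_{j|ki}+c_{k|ij}=0.
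\end{equation}
Since $B(\psi_j,\psi_j)=0$, these coefficients vanish unless $i,j,k$ are distinct. So $\Pi(\pi_lu,\pi_mu,\pi_nu)$ is a harmonic polynomial on each eigenspace, and it vanishes if $l=m=n$. On harmonic polynomials of degree $a$ on $V_n$, the operator $\cS$ acts as $-n^sa(a+d_n-2)/(d_n-1)$. The cases $a=1,2$ prove the first claim.

For the bounds, rename $P_{N_i}f_i$ as $f_i$. Integration by parts gives
\[
 \Pi(f_1,f_2,f_3)=-\frac13\sum_{i=1}^3\ip{[\phi(\abs\nabla),f_i\cdot\nabla]f_j,f_k},\qquad\{i,j,k\}=\{1,2,3\},
\]
and each summand is symmetric in $j,k$. For $i=2,3$ take $j=1$; the derivative then costs $L$. For $i=1$ we may cut $\phi$ off smoothly to an annulus of size $M$. Its kernel $h$ then satisfies $\int\abs y\abs{h(y)}dy\lesssim\Lambda/M$. By the mean value theorem, this summand is at most $C\Lambda M^{-1}\norm{\nabla f_1}_{q_1}\norm{\nabla f_2}_{q_2}\norm{f_3}_{q_3}$. This proves the bound for $\Pi_\bN$.

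The bound claimed for $\Theta_\bN$ follows for $\int_0^\infty\Pi(e^{-tA}f_1,e^{-tA}f_2,e^{-tA}f_3)\,dt$. This integral differs from $\Theta(f_1,f_2,f_3)$ only through terms with two equal indices. Their contribution consists of three sums of the form
\[
 \sum_nd_n^{-1}\Pi(\pi_nf_i,\pi_nf_j,R_nf_k),
\]
where the $R_n$ are radial multipliers of size $O(M^{-2s})$. We estimate $\pi_nf_i$ in $L^\infty$ by \eqref{eq:flat} and the other two factors in $L^2$. By Cauchy--Schwarz in $n$, each sum is $O(\Lambda LM^{-2s}\prod\norm{f_i}_2)$.
\end{proof}

A \emph{form} is a multilinear map $G(f_1,\dots,f_k)$ on $V$ that depends on finitely many Fourier modes. We put
\[
 \norm G=\sup\{\abs{G(f_1,\dots,f_k)}:\norm{f_i}_\infty\le1\}.
\]
A slot \emph{sees} a set of frequencies if $G$ depends only on those modes of that argument. When estimating, we insert in each slot a smooth projection onto a slightly larger annulus or ball. If $F$ and $G$ are forms with $\cS F=-G$, It\^o's formula gives
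\begin{equation}\label{eq:dynkin}
 \cI(G)=F(u_0)-\E F(u(\sigma))+\cI(\cB F).
\end{equation}

\begin{lemma}\label{lem:inverse}
Let $G$ be a $k$-linear form whose slots see frequencies $\le M$. Then $\norm{\overline G}\le C_kM^\delta\norm G$. Suppose that the average of $G$ over $\prod_{n\ge K^2}SO(V_n)$ vanishes, where $K\ge1$. Then there is a form $F$ with
\[
 \cS F=-G,\qquad\norm F\le C_kK^{-2s}M^\delta\norm G.
\]
Its slots see the same eigenspaces as those of $G$, and it is translation invariant if $G$ is.
\end{lemma}

\begin{proof}
Let $G_t(f_1,\dots,f_k)=\E G(\Gamma_tf_1,\dots,\Gamma_tf_k)$. As in Lemma \ref{lem:Z}, $\Gamma_tf-e^{-tA}f$ is at each point the terminal value of a martingale with quadratic variation $O(\norm f_2^2)$. Thus $\E\norm{\Gamma_tf}_r^r\le C_r\norm f_\infty^r$ for all $r<\infty$. Bernstein's and H\"older's inequalities with $r$ large give $\norm{G_t}\le C_kM^{\delta/2}\norm G$. Letting $t\to\infty$ proves the first claim.

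In a tensor representation of $SO(d)$, the Casimir operator $-\sum_{i<j}J_{ij}^2$ has eigenvalues $\sum_ia_i(a_i+d-2i)$, where $(a_i)$ is an integer highest weight. Its nonzero eigenvalues are thus at least $d-1$. Under our hypothesis the Hilbert--Schmidt norm of $G_t$ therefore decays at least at the rate $K^{2s}$. This norm is equivalent to $\norm\cdot$ up to a power of $M$, so
\[
 \norm{G_t}\le C_k\min\big(M^{\delta/2},M^{C_k}e^{-K^{2s}t}\big)\norm G.
\]
Take $F=\int_0^\infty G_t\,dt$. The last assertion holds because $\Gamma_t$ preserves eigenspaces and its law is invariant under conjugation by translations.
\end{proof}

To check the hypothesis of Lemma \ref{lem:inverse}, it suffices to find a closed subgroup over which the average vanishes.

\begin{lemma}\label{lem:average}
For a bounded weight, $\abs{\cI(\Pi)-\cI(\cK)}\lesssim\eta^{1/2}(X^4+E)$.
\end{lemma}

\begin{proof}
All dyadic expansions below converge absolutely, because $\norm u_{H^3}$ is bounded on $[0,\sigma]$. There are $O(\log2M)$ triples with a given $M$, so it suffices to show
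\begin{equation}\label{eq:goal}
 \big|\cI(\Pi_\bN)-\cI(\overline{\cB\Theta_\bN})\big|\lesssim\eta^{1/2}M^{-\gamma/4}(X^4+E).
\end{equation}
We repeatedly use $\eta^4=\eta E$ and
\begin{equation}\label{eq:scale}
 \norm{\Theta_\bN}\lesssim LM^{-2s},\qquad LM^{1-2s}(LM)^{-2\beta}=(L/M)^s.
\end{equation}
By Lemma \ref{lem:cubic} and \eqref{eq:point}, $\abs{\Theta_\bN(u)}\lesssim\eta EM^{2\delta-\gamma}$. By \eqref{eq:dynkin} we may thus replace $\Pi_\bN$ by $\cB\Theta_\bN$ in \eqref{eq:goal}.

Put $J=\lceil2/\gamma\rceil$ and $R=64(J+1)$, and write $f^\flat=f_{\le L/R}$ and $f^\sharp=f_{>L/R}$. At frequencies $\ge L/4$,
\begin{equation}\label{eq:sweep}
 B(u,u)=B(u^\sharp,u^\sharp)+\big(B(u^\flat,u)+B(u,u^\flat)\big).
\end{equation}
The first term contributes to $\cB\Theta_\bN$ a sum of quartic forms $Q$, obtained by inserting $-B(P_{K_1}\cdot,P_{K_2}\cdot)$ with $K_1,K_2>L/R$ in one slot of $\Theta_\bN$. We have $\norm Q\lesssim LM^{1-2s}$. All four slots of $Q$ have frequency $\gtrsim L$, and at least two have frequency $\gtrsim M$. Let $K=\max(K_1,K_2)$.

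\smallskip\noindent\emph{Step 1: $K\ge2^8M$.} Then $K_1,K_2\ge K/8$. Consider the subgroup that translates the modes $\abs k\ge K/16$ and fixes the others. Averaging over it annihilates $Q$, since $B$ has mean zero. So $\overline Q=0$, and Lemma \ref{lem:inverse} gives $F$ with $\cS F=-Q$ and $\norm F\lesssim LM^{1-2s}K^{\delta-2s}$. By \eqref{eq:point}, $\abs{F(u)}\lesssim\eta^4K^{-\gamma}$. In $\cB F$ we estimate the factor $B(u,u)$ by \eqref{eq:B4} and the other three factors in $L^4L^\infty$:
\begin{equation}\label{eq:quintic}
 \abs{\cI(\cB F)}\lesssim\norm F\,\eta K^{1+3\alpha+3\delta}(LM)^{-2\beta}X^4.
\end{equation}
By \eqref{eq:dynkin} and \eqref{eq:scale}, $\abs{\cI(Q)}\lesssim\eta K^{4\alpha-\gamma}(X^4+E)$. The sum over these $Q$ is acceptable in \eqref{eq:goal}.

\smallskip\noindent\emph{Step 2: $K<2^8M$.} There are $O(\log^22M)$ such forms. Placing all four factors in $L^4L^\infty$ gives
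\[
 \abs{\cI(Q-\overline Q)}\lesssim(L/M)^sM^{5\delta}X^4.
\]
On the other hand, Lemma \ref{lem:inverse} gives $F$ with $\cS F=\overline Q-Q$ and $\norm F\lesssim L^{1-2s}M^{1-2s+2\delta}$. Then $\abs{F(u)}\lesssim\eta^4M^{10\delta-\gamma}$, and \eqref{eq:quintic} holds with $M$ in place of $K$. Hence
\[
 \abs{\cI(Q-\overline Q)}\lesssim\eta(M/L)^sM^{4\alpha-\gamma}(X^4+E).
\]
The geometric mean of the two bounds is $O(\eta^{1/2}M^{-\gamma/3}(X^4+E))$, which is acceptable.

\smallskip\noindent\emph{Step 3: Sweeping.} The second term in \eqref{eq:sweep} describes advection by much larger scales. It is absent unless $L\ge R$. A direct estimate loses $L^\beta$, so we iterate the correction. Put $F_0=\Theta_\bN$. Given $F_j(f_1,f_2,f_3;g_1,\dots,g_j)$, define
\[
 G_{j+1}(f_1,f_2,f_3;g_1,\dots,g_{j+1})=-\sum_{i=1}^3F_j\big(\dots,B(g_{j+1}^\flat,f_i)+B(f_i,g_{j+1}^\flat),\dots;g_1,\dots,g_j\big),
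\]
where the displayed entry replaces $f_i$. Let $F_{j+1}$ solve $\cS F_{j+1}=-G_{j+1}$. The term that we must estimate is $\cI(G_1)$.

Let us check that Lemma \ref{lem:inverse} applies to $G_j$ for $1\le j\le J+1$, with $K\sim M$. Inductively, $G_j$ is translation invariant, its slot $f_i$ sees $N_i/2-2jL/R\le\abs k\le2N_i+2jL/R$, and its $g$-slots see $\abs k\le2L/R$. In particular $f_i$ is seen only in $[N_i/4,4N_i]$.
\begin{itemize}
\item If $N_2<32L$, change the sign of all modes $\abs k\ge L/4$. This is a rotation because $d_n$ is even, and it sends $G_j$ to $-G_j$.
\item If $N_2\ge32L$, average over translations of the modes $\abs k\ge N_2/4$. This acts only on $f_2$ and $f_3$. The result is invariant under translating $f_1,g_1,\dots,g_j$ alone. It vanishes, because $2jL/R<L/4$ and so their frequencies cannot sum to zero.
\end{itemize}
Thus $\overline{G_j}=0$. Since $\norm{G_{j+1}}\lesssim M\norm{F_j}$, we obtain
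\[
 \norm{F_j}\lesssim LM^{-2s}M^{-j(\gamma-\delta)}.
\]

Let $1\le j\le J$. By \eqref{eq:point}, $\abs{F_j(u)}\lesssim\eta^4M^{-\gamma}$. By \eqref{eq:sweep}, the difference $\cB F_j-G_{j+1}$ consists of two kinds of terms. In the first, one $f$-slot contains $B(u^\sharp,u^\sharp)$, which we estimate by \eqref{eq:B2}. In the second, one $g$-slot contains $B(u,u)_{\le L}$, which we estimate by \eqref{eq:B4}. In both cases we put the remaining $f$-slots in $L^4L^\infty$ and use \eqref{eq:point} in the remaining $g$-slots. With \eqref{eq:scale} this gives
\[
 \abs{\cI(\cB F_j-G_{j+1})}\lesssim\norm{F_j}(\eta M^{2\delta})^jM^{1+4\alpha}(LM)^{-2\beta}X^4\lesssim\eta M^{-\gamma/2}X^4.
\]
By \eqref{eq:dynkin}, $\cI(G_1)=\cI(G_{J+1})+O(\eta M^{-\gamma/2}(X^4+E))$. In $G_{J+1}$ we put the three $f$-slots and one $g$-slot in $L^4L^\infty$, and find
\[
 \abs{\cI(G_{J+1})}\lesssim\eta L^\beta M^{4\delta-J(\gamma-3\delta)}X^4\lesssim\eta M^{-1}X^4.
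\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Positivity of the Averaged Flux}\label{sec:flux}
This section is deterministic. For a small absolute constant $\epsilon\le\frac1{20}$, put
\begin{equation}\label{eq:weight}
 \omega(\lambda)=\frac1{\cosh(\epsilon\log(\lambda/N))},\qquad\phi(\lambda)=2\int_0^\lambda\omega(\lambda')\frac{d\lambda'}{\lambda'}.
\end{equation}
Then $\phi$ is a bounded weight, uniformly in $N$.

\begin{proposition}\label{prop:positive}
For the weight \eqref{eq:weight} and all $u\in V\cap H^3$, we have $\cK(u)\gtrsim N^{2-2s}\norm{u_N}_2^4$.
\end{proposition}

\begin{proof}
\emph{Step 1: The Kernel.} For fixed distinct $i,j,k$, abbreviate the three coefficients in \eqref{eq:c} as $c_i,c_j,c_k$. Let $\phi_i$ be the value of $\phi(\abs\nabla)$ on $\psi_i$, and let $\theta$ be evaluated at the three eigenvalues. Then
\[
 \Theta(u)=2\sum_{\{i,j,k\}}\theta\,(\phi_ic_i+\phi_jc_j+\phi_kc_k)\,u_iu_ju_k.
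\]
Under the Haar average each $\pi_nu$ is uniformly distributed on a sphere. Only monomials that are even in every coordinate survive, so
\[
 \cK(u)=\sum_{i,j,k}\theta\,c_i(\phi_ic_i+\phi_jc_j+\phi_kc_k)\,\overline{u_j^2u_k^2}.
\]
For distinct $j\in I_n$ and $k\in I_m$, the last factor is $e_me_n/(d_md_n)$ if $m\ne n$, and $e_n^2/(d_n(d_n+2))$ if $m=n$. Since $c_i+c_j+c_k=0$,
\[
 c_i(\phi_ic_i+\phi_jc_j+\phi_kc_k)=c_i^2(\phi_i-\phi_j)+\tfrac12(c_i^2+c_k^2-c_j^2)(\phi_j-\phi_k).
\]

The sum of $c_i^2$ over $I_l\times I_n\times I_m$ is the square of a Hilbert--Schmidt norm, so we may compute it with complex plane waves. Take wave vectors with $\abs\xi^2=n$, $\abs\zeta^2=m$ and $\abs{\xi+\zeta}^2=l$. Collinear pairs contribute nothing. Otherwise, polarize each wave either normal or parallel to the plane of $\xi$ and $\zeta$. Two normal polarizations contribute $0$. The mixed choices contribute $\abs{\xi\times\zeta}^2/n$ and $\abs{\xi\times\zeta}^2/m$. Two parallel ones contribute $\abs{\xi\times\zeta}^2(n-m)^2/(lmn)$. The total for this triangle is
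\[
 \frac{\abs{\xi\times\zeta}^2}{lmn}\big[l(m+n)+(n-m)^2\big].
\]
The sums of $c_j^2$ and $c_k^2$ are obtained by permuting $l,m,n$.

For $m\le n$ put $Q=m/n$ and $x=l/n$, let $\mu$ be the cosine of the angle between $\xi$ and $\zeta$, and set
\[
 \rho(x)=1+Q+\frac{(1-Q)^2}x,\qquad b(x)=2Q-1+\frac{1-Q}x.
\]
Write $\operatorname{avg}$ for the average over all lattice points with $\abs\xi^2=n$ and $\abs\zeta^2=m$. We have shown
\begin{equation}\label{eq:K}
 \cK(u)=\frac14\sum_{m\le n}w_{mn}\,\kappa(m,n)\,e_me_n,
\end{equation}
where $w_{mn}=2$ for $m<n$, $w_{nn}=d_n/(d_n+2)\ge\frac67$, and
\[
 \kappa(m,n)=n\operatorname{avg}\Big[(1-\mu^2)\theta_{lmn}\Big(\rho(x)\big(\phi(\sqrt l)-\phi(\sqrt n)\big)+b(x)\big(\phi(\sqrt n)-\phi(\sqrt m)\big)\Big)\Big].
\]

\smallskip\noindent\emph{Step 2: Comparison with the Logarithm.} Let $\kappa_0$ be the same expression for the weight $2\log\lambda$. Since $\abs{\lambda\omega'}\le\epsilon\omega$, we have for all $x>0$
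\[
 \big|\phi(\sqrt{nx})-\phi(\sqrt n)-\omega(\sqrt n)\log x\big|\le\epsilon\,\omega(\sqrt n)\max(x,1/x)^\epsilon\log^2x.
\]
If $Q\le\frac14$, then $\rho=O(1)$, while $\log x$ and $b(x)$ are $O(\sqrt Q)$. If $Q\ge\frac14$, we use $\rho\le6$ and $1-\mu^2\le x\le4$. In both cases
\[
 \abs{\kappa-\omega(\sqrt n)\kappa_0}\le C\epsilon\,\omega(\sqrt n)n^{1-s}Q^{2/5}
\]
with an absolute constant $C$. By Lemma \ref{lem:log} below,
\begin{equation}\label{eq:kappa}
 \kappa(m,n)\ge\omega(\sqrt n)\,n^{1-s}\Big(\frac{1_{Q\ge1/4}}{2400}-10^{-6}Q^{1/2}-C\epsilon Q^{2/5}\Big).
\end{equation}

\smallskip\noindent\emph{Step 3: Summation.} For dyadic $M$ let $E_M=\sum_{M^2\le n<4M^2}e_n$ and $y_M=\omega(M)^{1/2}M^{1-s}E_M$. Keeping only pairs $m,n$ in the same block, the positive term of \eqref{eq:kappa} contributes at least $3\cdot10^{-4}\sum y_M^2$ to $4\cK$.

If $n$ lies in the block $M$ and $m$ in the block $M'=2^{-i}M$, then $Q\le4^{1-i}$. The sum of $w_{mn}\omega(\sqrt n)n^{1-s}e_me_n$ over these pairs is at most $5\cdot2^{3i/5}y_My_{M'}$. By Cauchy--Schwarz, the negative terms cost at most
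\[
 5\sum_{i\ge0}2^{3i/5}\big(10^{-6}2^{1-i}+C\epsilon2^{-4i/5}\big)\sum_My_M^2\le(5\cdot10^{-5}+C'\epsilon)\sum_My_M^2.
\]
For $\epsilon$ small we get $\cK\gtrsim\sum y_M^2$. The claim follows, since $\norm{u_N}_2^2\le E_{N/2}+E_N$, with $E_{1/2}=0$.
\end{proof}

The remaining lemma covers all shells, including the lowest. It needs no equidistribution of lattice points, only the symmetry of the cube.

\begin{lemma}\label{lem:log}
For all eigenvalues $m\le n$, we have $\kappa_0(m,n)\ge n^{1-s}\big(\frac1{2400}1_{Q\ge1/4}-10^{-6}Q^{1/2}\big)$.
\end{lemma}

\begin{proof}
Put
\[
 a=1+Q,\quad z=\frac{1-Q}{1+Q},\quad r=1-z^2,\quad\ell=\log\frac1Q\ge2z,\quad y=\sqrt r\,\mu,\quad w=\frac{y^2}{1-y^2}.
\]
Then $x=a(1+y)$, $a=2/(1+z)$ and $1-z=2Q/a$.

\smallskip\noindent\emph{Moments.} The sphere $\abs\zeta^2=m$ is invariant under signed permutations of the coordinates. Hence $\mu$ is symmetrically distributed and $\operatorname{avg}\mu^2=\frac13$. So $\bE f=\frac32\operatorname{avg}[(1-\mu^2)f]$ is an expectation, invariant under $y\mapsto-y$. We claim
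\begin{equation}\label{eq:moments}
 \bE y^2\le\frac r3,\qquad\bE w\le\frac r{2+z^2},\qquad z^2\bE w^2\le\frac{r^2}8.
\end{equation}
The first two follow from Jensen's inequality, as $\lambda(1-\lambda)$ and $\lambda(1-\lambda)/(1-r\lambda)$ are concave in $\lambda=\mu^2$. The third follows from $(1-r\lambda)^2\ge4z^2\lambda(1-\lambda)$.

\smallskip\noindent\emph{The Factor $\theta$.} Let $D=2+Q^s$ if $Q<1$, and $D=1+2d_n/(d_n-1)$ if $Q=1$. Then $\frac23\le\frac{1+a}D\le1$. Put
\[
 \vartheta(x)=\frac D{D-1+x^s},\qquad G(x)=\rho(x)\log x+b(x)\ell.
\]
We have $n^sD\theta_{lmn}G=\vartheta G$, unless $Q<1$ and $x\in\{Q,1\}$. In those cases $n^sD\theta_{lmn}$ lies between $\frac{11}{12}\vartheta$ and $\vartheta$. Now $G(Q)=-\ell\le0$ and $G(1)=Q\ell$. The event $x=1$ has probability at most $\frac12$, since it implies $y<0$. Therefore
\begin{equation}\label{eq:G}
 \kappa_0\ge n^{1-s}\frac{1+a}{3D}\,\cG,\qquad\cG:=\frac2{1+a}\Big(\bE[\vartheta G]-\frac{Q\ell}{24}\Big).
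\end{equation}

\smallskip\noindent\emph{The Term with $\rho$.} Since $s\le1$ and $D\ge1+a$, we have $\vartheta(x)\ge\frac{1+a}{a+x}$ for $x\ge1$, and the reverse inequality for $x\le1$. Thus
\[
 \frac{\vartheta\rho\log x}{1+a}\ge\frac{\rho\log x}{a+x}=\Big(\frac{z^2}{1+y}+\frac r{2+y}\Big)\big(\log a+\log(1+y)\big).
\]
We symmetrize in $y$ and use
\[
 -\sum_\pm\frac{\log(1\pm y)}{1\pm y}\le3w+\frac76w^2,\qquad-\sum_\pm\frac{\log(1\pm y)}{2\pm y}\le\frac13y^2+\frac23w.
\]
Both follow by comparing power series. In the first, the coefficient of $y^{2j}$ on the left is $2\sum_{i\le2j}1/i\le3+\frac76(j-1)$. In the second it is $2t_{2j}$, where $t_0=0$ and $2t_i=t_{i-1}+1/i$; here $t_2=\frac12$, and $t_i\le\frac13$ for $i\ge4$. With \eqref{eq:moments} we obtain
\begin{equation}\label{eq:jump}
 \frac2{1+a}\bE[\vartheta\rho\log x]\ge(1+z^2)\log a-\frac{37}{144}r^2-\Big(\frac23+\frac73z^2\Big)\bE w.
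\end{equation}

\smallskip\noindent\emph{The Term with $b$.} We have $b=2Q^2/a-zy/(1+y)$, whose mean over $\pm y$ is $2Q^2/a+zw\ge0$. Both $b$ and $\vartheta$ are nonincreasing in $x$, so the mean of their product over $\pm y$ is at least the product of their means. Since $\vartheta$ is convex, its mean is at least $\vartheta(a)\ge\frac{1+a}{2a}$. Hence
\begin{equation}\label{eq:eddy}
 \frac2{1+a}\bE[\vartheta b]\ge\frac{(1-z)^2}2+\frac{z(1+z)}2\bE w.
\end{equation}

\smallskip\noindent\emph{Conclusion.} We combine \eqref{eq:jump} and \eqref{eq:eddy} with the bounds
\[
 \frac Q{1+a}\le\frac{1-z}3,\qquad\log a\ge\frac{2(1-z)}{3+z}\ge\frac23(1-z)\Big(1-\frac z3+\frac{z^2}{12}\Big).
\]
Setting $h(z)=59-69z+141z^2+5z^3+8z^4$, this gives
\[
 \frac{144}{1-z}\cG\ge h(z)+(68-72z)\ell+\frac{\bE w}{1-z}\big[72z(1+z)\ell-96-336z^2\big].
\]
The right side is affine in $\bE w$, so it suffices to examine the endpoints of the range allowed by \eqref{eq:moments}.

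At $\bE w=0$ it is at least $50$ if $z\le\frac{17}{18}$, and at least $119-4\ell$ otherwise. At $\bE w=r/(2+z^2)$ the coefficient of $\ell$ is at least $68-36z>0$, so we may replace $\ell$ by $2z$. The bracket becomes $-48(2+z^2)-144z^2(1-z)$, and the right side is at least
\begin{align*}
 h(z)+136z-144z^2-48(1+z)-72z^2(1-z^2)&=11+19z-75z^2+5z^3+80z^4\\
 &\ge11-56z^2+80z^4\ge\tfrac65.
\end{align*}
So $144\,\cG\ge(1-z)\min(\frac65,119-4\ell)$. Recall \eqref{eq:G} and $Q\le1-z\le2Q$. If $\ell\le28$, then $\kappa_0\ge n^{1-s}Q/540$. If $\ell>28$, then $\kappa_0\ge-n^{1-s}Q\ell/54\ge-10^{-6}n^{1-s}Q^{1/2}$.
\end{proof}

\section{Global Solutions and Blow-Up}\label{sec:global}
We can now prove the main result in the normalization $\nu^2=2$.

\begin{theorem}\label{thm:full}
Let $\frac12<s\le1$ and $p\ge3/\alpha^2$. Let $u_0\in V$ be smooth and satisfy \eqref{eq:small}, with $\eta$ small in terms of $s$ and $p$. Then the event $\Omega_0=\{\tau=T^*\}$ has probability at least $1-CE^{p/6-1}$, and
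\begin{equation}\label{eq:spectrum}
 \E\Big[1_{\Omega_0}\int_0^{T^*}\norm{u_N}_2^4\,dt\Big]\le CEN^{2s-2}\qquad\text{for all }N.
\end{equation}
If $s<1$, then $\E[1_{\Omega_0}T^*]\le C/E$. If $s=1$, then almost surely on $\Omega_0$ we have $T^*=\infty$ and $\limsup_{t\to\infty}t^{-1/2}\log\norm{u(t)}_{H^1}>0$.
\end{theorem}

\begin{proof}[Strategy of Proof]
A large fluctuation of $Z_N$ is possible only while there is energy at frequency $N$. Proposition \ref{prop:energy} limits this time, so the probabilities can be summed over an infinite time interval. For $s<1$ the same proposition can be summed over $N$, and conservation of energy then bounds the lifespan. For $s=1$ the corrected $H^3$ energy grows at the rate $\norm u_\infty^2$, and Gaussian tails make this rate logarithmic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
The bound \eqref{eq:spectrum} follows from Proposition \ref{prop:energy}.

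\smallskip\noindent\emph{Probability of $\Omega_0$.} By that proposition and conservation of energy, $\norm{u_N}_{L^rL^2}^r\lesssim E^{r/2-1}$ for $r\ge4$. On $\{\tau<T^*\}$ we have $\sigma_i=\tau$ for large $i$, and one of the two thresholds defining $\tau$ is attained. Markov's inequality, \eqref{eq:Z} and \eqref{eq:Y} give
\[
 \Pb(\tau<T^*)\lesssim\eta^{-p}\sum_NN^{2-\delta p}E^{p/2-1}+\eta^{-2p}E^{p-1}\lesssim E^{p/6-1}.
\]

\smallskip\noindent\emph{Blow-Up for $s<1$.} Here $\beta>0$, so $\norm u_{L^4L^2}\le\sum_NN^{-\beta}X_2\lesssim E^{1/4}$. Since $\norm{u(t)}_2^4=E^2$, this says that $\E\sigma\lesssim1/E$. Hence $\E[1_{\Omega_0}T^*]\le\E\tau\lesssim1/E$.

\smallskip\noindent\emph{Global Existence for $s=1$.} Take $\phi(\lambda)=\lambda^6$, so that Lemma \ref{lem:cubic} holds with $\Lambda=CM^6$. We always put the lowest frequency in $L^\infty$. By \eqref{eq:point}, on $[0,\sigma]$,
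\[
 \sum_\bN\abs{\Theta_\bN(u)}\le C\eta\norm u_{H^3}^2\le\tfrac12\norm u_{H^3}^2.
\]
Likewise $\sum_\bN\abs{\Pi_\bN(u)}\lesssim\norm u_{H^3}^3$. Using $\norm{P_LB(u,u)}_\infty\lesssim L\norm u_\infty^2$ and summing over $L\le M$, we also find
\[
 \sum_\bN\abs{\cB\Theta_\bN(u)}\lesssim\norm u_\infty^2\norm u_{H^3}^2+\norm u_\infty\norm u_{H^3}\norm{B(u,u)}_{H^2}\lesssim\norm u_\infty^2\norm u_{H^3}^2.
\]
We may therefore sum It\^o's formula over $\bN$. By \eqref{eq:flux}, the corrected energy
\[
 \cH=e^e+\norm u_{H^3}^2+\Theta(u)
\]
is a bounded continuous semimartingale on $[0,\sigma]$, with drift $\cB\Theta(u)\lesssim\norm u_\infty^2\cH$.

Put $\zeta=\sup_{q\ge2}q^{-1}\norm Z_q^2$. Split $u$ at the frequency $\cH$ and apply Bernstein's inequality with $q=\log\cH$. Since $\norm v_\infty\lesssim1$ by \eqref{eq:point},
\[
 \norm u_\infty\lesssim\cH^{3/q}\norm u_q+\cH^{-3/2}\norm u_{H^3}\lesssim1+\sqrt{\zeta\log\cH}.
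\]
The function $\log\log$ is increasing and concave. So It\^o's formula and \eqref{eq:gauss} yield, for each $t_0<\infty$,
\[
 \E\log\log\cH(\sigma_i\wedge t_0)\le\log\log\cH(0)+C\,\E\int_0^{\sigma_i\wedge t_0}(1+\zeta)\,dt\le C(t_0,u_0),
\]
uniformly in $i$. On $\Omega_0\cap\{T^*\le t_0\}$ we have $\cH(\sigma_i\wedge t_0)\to\infty$ by Proposition \ref{prop:local}. By Fatou's lemma this event has probability zero.

\smallskip\noindent\emph{Growth for $s=1$.} Put $I_j=\int_0^\infty\norm{u_{\le2^j}}_2^4\,dt$ for $j\ge1$. Summing \eqref{eq:spectrum} naively loses too much, so we sum the energies: $\norm{u_{\le2^j}}_2^2\lesssim\sum_{N\le2^j}\norm{u_N}_2^2$ by almost orthogonality. Minkowski's inequality in $L^2$ then gives $\E[1_{\Omega_0}I_j]\lesssim Ej^2$. By Fatou's lemma, $\liminf_jj^{-2}I_j<\infty$ almost surely on $\Omega_0$.

If $\log\norm{u(t)}_{H^1}=o(\sqrt t)$, then for any fixed $a>0$ and all large $j$ we would have $\norm{u_{\le2^j}}_2^2\ge E/2$ on $[0,aj^2]$. This would force $j^{-2}I_j\to\infty$, a contradiction.
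\end{proof}

It remains to return to the original variables.

\begin{proof}[Proof of Theorem \ref{thm:short}]
Choose $p\ge3/\alpha^2$ with $p/3-2\ge j$. We may assume that $\varepsilon$ is small, since otherwise the statement holds with $\Omega_0=\emptyset$ and $C$ large. The rescaled datum $\tilde u_0=2\nu^{-2}u_0$ satisfies
\[
 E=\norm{\tilde u_0}_2^2\le4\varepsilon^2,\qquad\norm{\tilde u_0}_{H^2}^3=2\varepsilon E\le E.
\]
So \eqref{eq:small} holds with $\eta=E^{1/3}$, and Theorem \ref{thm:full} applies. The exceptional probability is $O(\varepsilon^{p/3-2})$. For $s<1$, the bound $C/E$ on the rescaled lifespan becomes $C\nu^2\norm{u_0}_2^{-2}$ in the original time, and the vorticity integral diverges by Proposition \ref{prop:local}. For $s=1$, global existence and the growth statement are unaffected by the rescaling. Removing a null set from $\Omega_0$ completes the proof.
\end{proof}

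\end{document}
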